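\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Finite covers of symplectic Calabi--Yau $4$-manifolds]{Finite covers of symplectic Calabi--Yau $4$-manifolds and the classification in the residually finite case}
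\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed symplectic $4$-manifold with trivial canonical class and $b_1(M)>0$. We construct a map from $M$ to a $T^2$-bundle over $T^2$ that induces an isomorphism of profinitely completed fundamental groups and is a homology equivalence for all local coefficient systems on the target. This proves the conjecture of Friedl and Vidussi that $vb_1(M;\F_p)\le 4$ for every prime $p$. It also shows that a closed symplectic $4$-manifold with trivial canonical class and residually finite fundamental group is homeomorphic to the $K3$ surface or to a $T^2$-bundle over $T^2$.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{SCY manifold} is a closed connected symplectic $4$-manifold $M$ whose canonical class vanishes in $H^2(M;\Z)$. Covers are always connected. A finite cover of an SCY manifold is again SCY. By a \emph{torus bundle} we mean an orientable $4$-manifold that is a $T^2$-bundle over $T^2$. The known SCY manifolds are the $K3$ surface and the torus bundles, and it is conjectured that there are no others. Write $vb_1(M;\F_p)$ for the supremum of $\dim H_1(M';\F_p)$ over all finite covers $M'$ of $M$.

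\subsection*{Previous results}
Morgan and Szab\'o \cite{MS} proved that a simply connected SCY manifold is homeomorphic to $K3$. The main general constraint is due to Bauer \cite{Bau} and Li \cite{Li}: an SCY manifold either has $b_1=0$ and $\chi=24$, or satisfies
\begin{equation}\label{BL}
\chi=\sigma=0,\qquad 2\le b_1\le 4,\qquad b^+=b^-=b_1-1 .
\end{equation}
In the first case it has no nontrivial finite covers, since $\chi$ is multiplicative. In the second case the theorem controls only rational homology.

Friedl and Vidussi \cite{FV11} proved that if an SCY manifold admits a free circle action, then the orbit space is a $T^2$-bundle over $S^1$ and, apart from one possible exceptional case, the manifold is a torus bundle. They conjectured that \emph{every} SCY manifold satisfies $vb_1(M;\F_p)\le4$. Other classification results assume a fibration \cite{Bay,FV13,LN} or a suitable finite symmetry \cite{Chen}.

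Without such geometric hypotheses, the strongest classification results we know for $b_1>0$ are in \cite{FV13}. If $G=\pi_1M$ is residually finite and $H^2(G;\Z G)=0$, then $M$ is aspherical. If $G$ is \emph{assumed} to be the group of a $4$-dimensional infrasolvmanifold, then $G$ determines $M$ up to homeomorphism. That paper restates the conjecture, and leaves open even whether $G$ can be $\Z^2$.

\subsection*{New results}
We assume no group action or fibration, and in Theorem \ref{A} and Corollary \ref{B} we impose no further condition on the fundamental group.

\begin{mainthm}\label{A}
Let $M$ be an SCY manifold with $b_1(M)>0$, and let $N$ be the intersection of all finite index subgroups of $\pi_1M$. Then $\pi_1M/N$ is the fundamental group of a torus bundle $B$, and the cover of $M$ with fundamental group $N$ has the integral homology of a point.

In particular $N$ is perfect, and the classifying map $M\to B$ induces an isomorphism on homology with coefficients in every local system on $B$.
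\end{mainthm}

\begin{maincor}[The Friedl--Vidussi conjecture]\label{B}
For every SCY manifold $M$ and every prime $p$ we have $vb_1(M;\F_p)\le4$. If $b_1(M)>0$, then equality holds, and every finite cover of $M$ has the integral cohomology ring of a torus bundle.
\end{maincor}

\begin{maincor}\label{C}
If the fundamental group of an SCY manifold is residually finite (for instance linear) or residually solvable, then the manifold is homeomorphic to the $K3$ surface or to a torus bundle.
\end{maincor}

We do not prove that $N$ is always trivial, and we make no claim about diffeomorphism types.

\subsection*{Outline}
The bound for $p=2$ is a short consequence of theorems of Taubes and Baraglia (Section~\ref{s:two}). The main work is to deduce everything else from it. In Sections~\ref{s:tori} and~\ref{s:map} we construct a map of odd degree from a finite cover of $M$ to a torus bundle. The hardest case uses an exact formula for the torsion in abelian covers, obtained by counting pseudoholomorphic tori. In Sections~\ref{s:sign} and~\ref{s:proof} we show that the kernel of this map on $\pi_1$ dies in every finite quotient. For this we use a higher signature twice, first over finite fields of characteristic $2$ and then over $\C$.

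\section{The prime $2$, and polycyclic groups}\label{s:two}

As in \cite{MS,Bau,Li}, we compare Taubes' theorems with a mod $2$ formula for the Seiberg--Witten invariants of spin structures.

\begin{proposition}\label{two}
Let $X$ be SCY with $b_1(X)>0$. Then $\dim H^1(X;\F_2)\le4$. If equality holds, then some product of four elements of $H^1(X;\F_2)$ is nonzero.
\end{proposition}

\begin{proof}
Let $a_1,\dots,a_b$ be a basis of $H^1(X;\Z)$ and put $r=4-b$. The reductions of the $a_i$ span the $b$-dimensional kernel $W$ of the Bockstein $\beta\colon H^1(X;\F_2)\to H^2(X;\Z)$. The canonical spin$^c$ structure comes from a spin structure $s$. For $A\in H^1(X;\F_2)$ let $q(A)\in\F_2$ be the Seiberg--Witten invariant of the spin structure $s+A$, taken in Taubes' chamber if $b^+=1$. The underlying spin$^c$ structure is the canonical one twisted by $\beta(A)$.

By Taubes \cite{T1}, the canonical spin$^c$ structure has invariant $\pm1$, and its twists by nonzero torsion classes have invariant $0$. Hence $q$ is the indicator function of $W$.

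On the other hand, for spin manifolds satisfying \eqref{BL}, Baraglia \cite[Theorems 1.1(3) and 1.6]{Bar} proves that
\begin{equation}\label{bar}
\sum_{I\subset\{1,\dots,r\}}q\Big(A+\sum_{i\in I}A_i\Big)=\langle A_1\cdots A_r\,a_1\cdots a_b,[X]\rangle\pmod 2
\end{equation}
for all $A,A_1,\dots,A_r\in H^1(X;\F_2)$. The case $r=0$ is due to Ruberman and Strle \cite{RS}.

If $\dim H^1(X;\F_2)\ge4$, choose $A_1,\dots,A_r$ independent modulo $W$. Taking $A=0$ shows that the right side of \eqref{bar} is $1$. If the dimension were at least $5$, we could take $A$ outside the span of $W$ and the $A_i$, and the left side would be $0$.
\end{proof}

We use the following facts about a virtually polycyclic group $P$.

\begin{itemize}
\item[(P1)] $P$ is finitely presented and residually finite, and has a normal poly-$\Z$ subgroup $Q$ of finite index. In particular, if $S\lhd P$ is finite, then $P$ contains $S\times Q$ with finite index. A poly-$\Z$ group of Hirsch length $n$ is a Poincar\'e duality group of dimension $n$, and its group ring over $\Z$ or a field is a Noetherian domain.
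\item[(P2)] (Roseblade \cite{Ro}.) Simple $\Z P$-modules are finite. Hence every nonzero finitely generated $\Z P$-module has a nonzero finite quotient module.
\item[(P3)] (Hall \cite{Ha}.) If $P$ is polycyclic, every finitely generated $\Z P$-module $A$ has a free abelian subgroup $A_0$ such that $A/A_0$ is a torsion group involving only finitely many primes. Hence if $A\otimes\Q\ne0$, then $A/pA\ne0$ for all but finitely many primes $p$.
\end{itemize}

If a finitely generated group maps onto $P$ with kernel $N$, then $N$ is the normal closure of a finite set. So $H_1(N;\Z)$ is a finitely generated $\Z P$-module.

\begin{lemma}\label{rank}
For every prime $p$, a virtually polycyclic group of Hirsch length $n$ has a finite index subgroup that maps onto $(\Z/p)^n$.
\end{lemma}

\begin{proof}
We may assume that $n>0$ and that the group is $Q\rtimes\langle t\rangle$ with $Q$ poly-$\Z$. By induction a finite index subgroup $Q_0\le Q$ maps onto $(\Z/p)^{n-1}$. Some power $t^j$ with $j>0$ normalizes $Q_0$ and acts trivially on $H_1(Q_0;\F_p)$. Take $Q_0\rtimes\langle t^j\rangle$.
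\end{proof}

\section{Counting tori when $b^+=1$}\label{s:tori}

This section proves the following.

\begin{proposition}\label{sol}
Let $X$ be an SCY manifold all of whose finite covers have $b_1=2$. Let $\phi\colon\pi_1X\to\Z^2$ be an epimorphism, and assume that $H^2(\Z^2;\Q)\to H^2(X;\Q)$ is nonzero. Then a finite index subgroup of $\pi_1X$ has a polycyclic quotient of Hirsch length at least $3$.
\end{proposition}

A \emph{lattice} means a finite index subgroup $\Lambda\le\Z^2$. The corresponding cover $X_\Lambda$ satisfies the same hypotheses, so we may replace $X$ by $X_\Lambda$ at any time. Put
\[ \cA=H_1(\ker\phi;\Z). \]
This is a finitely generated $\Z[\Z^2]$-module. It suffices to find, for some lattice $\Lambda$, a quotient $\Z[\Lambda]$-module of $\cA$ that is infinite and finitely generated over $\Z$.

\subsection{Gromov invariants}
Let $F_\Lambda\in H^2(X_\Lambda;\Z)$ be the pullback of the orientation class under the classifying map $X_\Lambda\to\R^2/\Lambda$. It is the product of a basis of $H^1(X_\Lambda;\Z)$, it is not torsion, and $F_\Lambda^2=0$. We identify $H^2$ and $H_2$ by Poincar\'e duality.

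The intersection form of $X_\Lambda$ has signature $(1,1)$. Two real classes in the forward cone $\{x^2\ge0,\ x\cdot[\omega]>0\}$ have nonnegative product, and the product vanishes only if they are proportional and of square zero. Orient $\R^2$ so that the classes $F_\Lambda$ lie in the forward cone. Define the \emph{degree} of a class $e$ by $\deg e=F_\Lambda\cdot e$. For $d\ge1$ put
\[ \cS_d(\Lambda)=\{e\in H_2(X_\Lambda;\Z): e^2=0,\ \deg e=d\}. \]
These classes lie on the boundary ray of the forward cone that does not contain $F_\Lambda$. Thus $\cS_d(\Lambda)$ is empty or a coset of the torsion subgroup. It is nonempty for some $d$, because that ray is rational.

Let $\SW_\pm(e)$ be the invariants of the canonical spin$^c$ structure twisted by $e$, where $+$ denotes Taubes' chamber. We use three standard facts. First, as $X_\Lambda$ is spin and hence minimal, $\SW_+(e)$ equals Taubes' Gromov invariant $\Gr(e)$ \cite{T3,LL2}. Second, charge conjugation gives $\SW_-(e)=\pm\SW_+(-e)$, which vanishes if $e\cdot[\omega]>0$. Third, for $e^2=0$ the wall crossing formula \cite{LL1,OT} reads $\SW_+(e)-\SW_-(e)=\eps_\Lambda\,F_\Lambda\cdot e$, with a sign $\eps_\Lambda=\pm1$ independent of $e$. Together they give
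\begin{equation}\label{wall}
\Gr(e)=\eps_\Lambda\, d\qquad\text{for all } e\in\cS_d(\Lambda).
\end{equation}

Next we recall how $\Gr(e)$ is computed \cite{T2}; see also \cite[\S2]{IP}. A generic compatible almost complex structure $J$ has no nonconstant holomorphic spheres, since simple spheres have index $-2$. For any compatible $J$ without spheres, the adjunction formula shows that every irreducible $J$-curve $C$ has $C^2\ge0$, with equality exactly for embedded tori. Expanding $e^2=0$ and using the property of the forward cone, we see that
\begin{equation}\label{comp}
\text{every component of a $J$-curve in a class of $\cS_d(\Lambda)$ is an embedded torus of positive degree.}
\end{equation}

For generic $J$ there are finitely many embedded tori in each homology class. Moreover, the normal deformation operator of each such torus $T$ is invertible on every finite unbranched cover of $T$. The sign $\sgn T$ is given by the mod $2$ spectral flow from this operator to a complex linear one. Taubes' definition of $\Gr$ gives
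\begin{equation}\label{prod}
1+\sum_{d\ge1}\ \sum_{e\in\cS_d(\Lambda)}\Gr(e)\,t^d=\prod_{\deg T>0}f_T(t^{\deg T})^{\sgn T},
\end{equation}
where each $f_T(z)$ is one of
\[ \frac1{1-z},\qquad 1+z,\qquad \frac{1+z}{1+z^2},\qquad\frac{(1+z)(1-z^2)}{1+z^2}. \]
We only need that $(1-z)f_T(z)$ is a power series in $z^2$.

By \eqref{wall} and \eqref{comp}, $X$ contains a torus $T$ of square zero and positive degree. Then $\phi$ maps $\pi_1T$ isomorphically onto a lattice. Replace $X$ by the cover corresponding to this lattice. Now $\phi$ splits, and $T$ lifts to a torus of degree one. Its preimage in any $X_\Lambda$ also has degree one, so all the sets $\cS_d(\Lambda)$ are nonempty. The splitting gives $H_1(X_\Lambda;\Z)=\cA_\Lambda\oplus\Lambda$, where $\cA_\Lambda$ denotes the coinvariants. Thus $\cA_\Lambda$ is finite, and by duality
\[ h(\Lambda):=|\cA_\Lambda|=|\operatorname{Tors}H_2(X_\Lambda;\Z)|=|\cS_d(\Lambda)|. \]
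If $\Lambda'\le\Lambda$, then $\cA_{\Lambda'}\to\cA_\Lambda$ is onto, so $h(\Lambda')\ge h(\Lambda)$.

\subsection{A formula for the torsion of covers}
Choose $\mu_\Lambda\in\C$ with $|\mu_\Lambda|\ge1$ and
\[ \mu_\Lambda+\mu_\Lambda^{-1}=2-\eps_\Lambda h(\Lambda). \]
Note that $\mu_\Lambda$ is an algebraic unit.

\begin{lemma}\label{hecke}
Let $n$ be an odd prime. Each of the $n+1$ sublattices $\Lambda'\le\Lambda$ of index $n$ has $\eps_{\Lambda'}=\eps_\Lambda$, and
\begin{equation}\label{star}
\sum_{[\Lambda:\Lambda']=n}h(\Lambda')=n\,h(\Lambda)+\eps_\Lambda\big(2-\mu_\Lambda^n-\mu_\Lambda^{-n}\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $h,\eps,\mu$ for the data of $\Lambda$. Fix a generic $J$ on $X_\Lambda$, and let $\nu_d$ be the signed number of embedded $J$-tori of degree $d$. By \eqref{wall}, the left side of \eqref{prod} is
\[ 1+\frac{\eps ht}{(1-t)^2}=\frac{(1-\mu t)(1-\mu^{-1}t)}{(1-t)^2}. \]
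Take logarithms in \eqref{prod} and compare the coefficients of $t$ and of $t^n$. As $n$ is an odd prime, we get
\begin{equation}\label{count}
\nu_1=\eps h,\qquad \nu_1+n\nu_n=2-\mu^n-\mu^{-n}.
\end{equation}
If $T$ has degree $n$, then $\phi(\pi_1T)$ has index $n$ in $\Lambda$. Let $\nu(\Lambda')$ be the signed number of such tori with $\phi(\pi_1T)=\Lambda'$, so that $\nu_n=\sum_{\Lambda'}\nu(\Lambda')$.

Fix $\Lambda'$. Let $\pi\colon X_{\Lambda'}\to X_\Lambda$ be the covering map and put $J'=\pi^*J$. There are no $J'$-spheres. So by \eqref{comp}, every $J'$-curve in a class $e'\in\cS_1(\Lambda')$ is a single embedded torus $T'$ of multiplicity one. The map $\pi_*$ is an isomorphism on $H_2(\,\cdot\,;\R)$ that rescales the intersection form. Hence $T=\pi(T')$ has square zero and is an embedded torus. The map $T'\to T$ is a covering, and its degree times $\deg T$ equals $n$. Therefore the $J'$-tori of degree one are exactly:
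\begin{enumerate}
\item[(i)] the preimages of the $J$-tori of degree one;
\item[(ii)] the $n$ lifts of each $J$-torus $T$ of degree $n$ with $\phi(\pi_1T)=\Lambda'$.
\end{enumerate}
All of them are nondegenerate, and $\sgn T'=\sgn T$. In case (i) the equality of signs holds because the nontrivial irreducible real representations of $\Z/n$ are of complex type, and so contribute even spectral flow (compare \cite[\S4]{IP}).

By Gromov compactness and the implicit function theorem, the curves in the class $e'$ for a generic structure near $J'$ correspond bijectively, with signs, to those for $J'$. So $\Gr(e')$ is the signed number of $J'$-tori in the class $e'$. Summing over $\cS_1(\Lambda')$ and using \eqref{wall}, we obtain
\begin{equation}\label{cover}
\eps_{\Lambda'}h(\Lambda')=\nu_1+n\,\nu(\Lambda').
\end{equation}

To compare signs, note that $\pi^*$ is injective on $H^2(X_\Lambda;\Z)$. Indeed it is injective rationally, and on torsion it is dual to the surjection $\cA_{\Lambda'}\to\cA_\Lambda$. Take $e\in\cS_1(\Lambda)$ and put $e'=\pi^*e\in\cS_1(\Lambda')$. The deck group $\Z/n$ permutes the tori in the class $e'$, preserving signs. The fixed ones are of type (i), so by injectivity they are the preimages of the tori in the class $e$. Hence $\Gr(e')\equiv\Gr(e)\pmod n$. By \eqref{wall} this gives $\eps_{\Lambda'}=\eps$.

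Finally, sum \eqref{cover} over $\Lambda'$ and use \eqref{count}.
\end{proof}

\begin{lemma}\label{hyp}
Some lattice $\Lambda$ has $|\mu_\Lambda|>1$.
\end{lemma}

\begin{proof}
Otherwise $h(\Lambda)\le4$ for all $\Lambda$. Finitely generated modules over $R=\Z[\Z^2]$ are residually finite, and each finite quotient module of $\cA$ is a quotient of some $\cA_\Lambda$. Hence $\cA$ is finite.

We claim that $\cA=0$. Put $H_j=H_j(X;R)$, so that $H_0=\Z$ and $H_1=\cA$. Consider the spectral sequence
\[ E_2^{i,j}=\Ext^i_R(H_j,R)\ \Longrightarrow\ H^{i+j}(X;R)\cong\overline{H_{4-i-j}}. \]
The module $\Ext^i_R(\Z,R)$ is the trivial module $\Z$ for $i=2$, and is zero otherwise. The ring $R$ is regular and all its maximal ideals have height $3$. So $\Ext^i_R(\cA,R)=0$ for $i\ne3$, while $\Ext^3_R(\cA,R)$ is finite and vanishes only if $\cA=0$.

Total degrees $0$ and $1$ give $H_4=H_3=0$. Since $\chi(X)=0$, the module $H_2$ is $R$-torsion. Total degree $2$ now gives $H_2\cong\Z$ with trivial action. Thus $E_2^{1,2}=E_2^{0,3}=E_2^{4,0}=E_2^{5,0}=0$. It follows that the finite group $E_2^{3,1}$ embeds in $H^4(X;R)\cong\Z$, which proves the claim.

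So $h(\Lambda)=1$ for all $\Lambda$. Since $2-\mu^3-\mu^{-3}=\eps h(3-\eps h)^2$, formula \eqref{star} with $n=3$ reads $4=3+(3-\eps)^2$. This is false for $\eps=\pm1$.
\end{proof}

Replacing $X$ by a cover, we may assume that $\rho:=|\mu_{\Z^2}|>1$. Put $\rho_\Lambda=|\mu_\Lambda|$. By Lemma \ref{hecke}, all lattices of odd index have the same sign $\eps$. Since they satisfy $h(\Lambda)\ge h(\Z^2)$, for all of them we have
\[ \rho_\Lambda>1,\qquad \mu_\Lambda=-\eps\rho_\Lambda,\qquad h(\Lambda)=\rho_\Lambda+\rho_\Lambda^{-1}+2\eps . \]
For such $\Lambda$, formula \eqref{star} becomes
\[ \sum_{[\Lambda:\Lambda']=n}\big(h(\Lambda')-h(\Lambda)\big)=\big(\rho_\Lambda^n+\rho_\Lambda^{-n}\big)-\big(\rho_\Lambda+\rho_\Lambda^{-1}\big). \]
The $n+1$ summands are nonnegative and their sum is positive. This has two consequences.
\begin{itemize}
\item[(G1)] If $\Lambda$ has odd index and $[\Lambda:\Lambda']=n$ is an odd prime, then $\rho_{\Lambda'}\le\rho_\Lambda^n$. Equality holds for at most one such $\Lambda'$.
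\item[(G2)] For the odd primes $n$ there are lattices $\Lambda_n$ of index $n$ in $\Z^2$ with $\frac1n\log h(\Lambda_n)\to\log\rho$.
\end{itemize}

\subsection{Mahler measure}
The \emph{order} of a finitely generated torsion module over $\Z[\Z^r]$ is the greatest common divisor of its zeroth Fitting ideal. Let $m(\cdot)$ denote the logarithmic Mahler measure. It is additive under products, and nonnegative on nonzero integral Laurent polynomials. We quote two results.
\begin{itemize}
\item[(M1)] (\cite[Theorem 21.1]{Sch}, \cite[Theorem 3]{Le}.) Let $A$ be a finitely generated torsion $\Z[\Z^r]$-module of order $\Delta$. Then
\[ \limsup\frac{\log|\operatorname{Tors}_\Z A_\Lambda|}{[\Z^r:\Lambda]}=m(\Delta) \]
as the length of the shortest nonzero vector of the finite index subgroup $\Lambda$ tends to infinity. For $r=1$ the upper limit is a limit.
\item[(M2)] (Boyd \cite{Bo}.) For $\Delta\ne0$ we have $m(\Delta(x,x^j))\to m(\Delta(x,y))$ as $j\to\infty$.
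\end{itemize}

We now write $\Z^2$ multiplicatively. Since $\cA_{\Z^2}$ is finite, $\cA$ is a torsion module. Let $\Delta$ be its order. For a primitive element $u\in\Z^2$, completed to a basis $u,t$, the $\Z[t^{\pm1}]$-module $\cA/(u-1)\cA$ is torsion for the same reason. Let $\Delta_u$ be its order. Fitting ideals commute with base change, so the specialization $\Delta|_{u=1}$ divides $\Delta_u$. By (M1),
\begin{equation}\label{dir}
\lim_{n\to\infty}\tfrac1n\log h(\langle u,t^n\rangle)=m(\Delta_u).
\end{equation}

\begin{lemma}\label{direction}
There is a primitive $u\in\Z^2$ with $m(\Delta_u)=\log\rho$.
\end{lemma}

\begin{proof}
Suppose that some nontrivial element lies in infinitely many of the lattices $\Lambda_n$ of (G2). Write it as $u^k$ with $u$ primitive and $k>0$. Each such $\Lambda_n$ with $n>k$ contains $u$, and therefore equals $\langle u,t^n\rangle$. The lemma then follows from \eqref{dir}.

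Otherwise the length of the shortest vector of $\Lambda_n$ tends to infinity, and (M1) gives $\log\rho\le m(\Delta)$. We show that this is impossible. Let $\Lambda'$ be any lattice of index $3$, and choose a basis $x,y$ of $\Z^2$ with $\Lambda'=\langle x^3,y\rangle$. Put $u_j=yx^{-3j}$. The lattices $\langle u_j,x^{3^k}\rangle$, $k\ge1$, form a chain starting at $\Lambda'$ with successive indices $3$. By (G1),
\[ h(\langle u_j,x^{3^k}\rangle)\le\rho_{\Lambda'}^{\,3^{k-1}}+3. \]
So \eqref{dir} gives
\[ m(\Delta(x,x^{3j}))\le m(\Delta_{u_j})\le\tfrac13\log\rho_{\Lambda'}. \]
Letting $j\to\infty$ and using (M2), we get $\rho_{\Lambda'}\ge\rho^3$. This holds for all four lattices of index $3$, contradicting (G1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{sol}]
Take $u$ as in Lemma \ref{direction}. If $g\in\Z[t]$ has leading coefficient $a$, then $e^{m(g)}=\pm a\prod_{|\alpha|>1}\alpha$, where $\alpha$ runs over the roots of $g$. It is classical that this number is an algebraic integer. Since $e^{m(\Delta_u)}=\rho>1$ is an algebraic unit, $\Delta_u$ has an irreducible factor $g\in\Z[t]$ such that $e^{m(g)}$ is a unit greater than $1$.

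Let $g$ have degree $d$, leading coefficient $a$, constant coefficient $c\neq0$, and $s$ roots of modulus greater than $1$. Then $0<s<d$, since otherwise $e^{m(g)}$ would be a rational integer. Let $\Gamma$ be the Galois group of $g$. It is transitive on the roots, so
\[ 1=\prod_{\gamma\in\Gamma}\big|\gamma(e^{m(g)})\big|=\big(|a|\,|c/a|^{s/d}\big)^{|\Gamma|}. \]
Thus $|a|^{d-s}|c|^s=1$, and so $|a|=|c|=1$. Hence $\Z[t^{\pm1}]/(g)$ is free abelian of rank $d$.

Since $g$ divides $\Delta_u$, the prime ideal $(g)$ lies in the support of $\cA/(u-1)\cA$. So $\cA/(u-1,g)\cA$ is a finitely generated module of positive rank over $\Z[t^{\pm1}]/(g)$. It is therefore infinite and finitely generated over $\Z$, as required.
\end{proof}

\section{A map of odd degree to a torus bundle}\label{s:map}

\begin{lemma}\label{bundle}
Let $P$ be a torsion-free virtually polycyclic group of Hirsch length $4$ with $b_1(P)\ge2$ and $H_4(P;\Q)\ne0$. Then $P$ is the fundamental group of a torus bundle.
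\end{lemma}

\begin{proof}
The kernel $L$ of an epimorphism $P\to\Z^2$ is torsion-free and virtually $\Z^2$. So it is $\Z^2$ or the Klein bottle group. Since $H_4(P;\Q)=H_2(\Z^2;H_2(L;\Q))$ is nonzero, $L=\Z^2$. Every extension of $\Z^2$ by $\Z^2$ is realized by a smooth $T^2$-bundle over $T^2$, because the inclusion of the affine group of $T^2$ into its space of self-homotopy equivalences is a homotopy equivalence. The total space is orientable since $H_4(P;\Q)\neq0$.
\end{proof}

\begin{proposition}\label{map}
Let $M$ be SCY with $b_1(M)>0$. Then there are a finite cover $X$ of $M$, a torus bundle $B$, and an epimorphism $\pi_1X\to\pi_1B$. Moreover, every $\pi_1$-surjective map from an SCY manifold to a torus bundle has odd degree.
\end{proposition}

\begin{proof}
Consider all epimorphisms $\phi\colon G\to P$, where $G=\pi_1X$ for a finite cover $X$ of $M$ and $P$ is virtually polycyclic. By Proposition \ref{two} and Lemma \ref{rank}, the Hirsch length $\ell$ of $P$ is at most $4$. Choose $\phi$ with $\ell$ maximal. Then $2\le b_1(M')\le\ell$ for every finite cover $M'$ of $M$. Passing to finite index subgroups, we may assume that $P$ is poly-$\Z$ and an orientable Poincar\'e duality group.

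Put $N=\ker\phi$. The abelian group $N/[G,N]$ is finitely generated, so $G/[G,N]$ is polycyclic. By maximality of $\ell$, the group $N/[G,N]$ is finite. The five-term exact sequence now gives
\[ b_1(P)=b_1(X),\qquad H^2(P;\Q)\hookrightarrow H^2(G;\Q)\hookrightarrow H^2(X;\Q). \]

If $\ell=2$, then $P=\Z^2$, and Proposition \ref{sol} contradicts maximality. If $\ell=3$, then $H^4(P;\Q)=0$. So $H^2(P;\Q)$ is an isotropic subspace of $H^2(X;\Q)$, of dimension $b_2(P)=b_1(P)=b_1(X)$. This contradicts $b^\pm(X)=b_1(X)-1$. Hence $\ell=4$, and Lemma \ref{bundle} gives the first assertion.

Now let $f\colon X\to B$ be any $\pi_1$-surjective map from an SCY manifold to a torus bundle. By Lemma \ref{rank}, $B$ has a finite cover $B'$ with $\dim H^1(B';\F_2)\ge4$. The pullback $f'\colon X'\to B'$ has the same degree as $f$. It is $\pi_1$-surjective, so it is injective on $H^1(\,\cdot\,;\F_2)$. By Proposition \ref{two} it is bijective on $H^1(\,\cdot\,;\F_2)$, and therefore nonzero on $H^4(\,\cdot\,;\F_2)$. So the degree is odd.
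\end{proof}

\section{A hermitian higher signature}\label{s:sign}

This section is purely topological. Let $X$ be a closed connected oriented smooth $4$-manifold and $B$ an oriented torus bundle. Let $f\colon X\to B$ induce an epimorphism $G=\pi_1X\to P=\pi_1B$ with kernel $N$, and let $\bar X$ be the cover of $X$ with fundamental group $N$.

Let $k$ be $\Z$ or a field with involution. Let $V$ be a finitely generated free $k$-module with an action of $G$ that preserves a nonsingular hermitian form. Give $R=k[P]$ the involution $\overline{\lambda g}=\bar\lambda g^{-1}$, and put
\[ C=C_*(X;V\otimes_kR), \]
where $G$ acts diagonally on the coefficients. This is a finite complex of finitely generated free $R$-modules, and it satisfies Poincar\'e duality $H^i(\Hom_R(C,R))\cong\overline{H_{4-i}(C)}$. By Shapiro's lemma $H_i(C)=H_i(\bar X;V)$, which equals $H_i(N;V)$ for $i\le1$.

The first lemma is a standard duality argument; compare \cite{Eck}.

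\begin{lemma}\label{dual}
Suppose that $\chi(X)=0$ and $H_1(N;V)=0$. Suppose also that either $H_0(N;V)=0$, or $V=k=\Z$ with trivial action. Then $H_i(C)=0$ for all $i>0$.
\end{lemma}

\begin{proof}
In both cases $\Ext^i_R(H_0(C),R)=0$ for $i\le3$. In the second case this holds because $P$ is a Poincar\'e duality group of dimension $4$. The universal coefficient spectral sequence and duality give $H_4(C)=H_3(C)=0$ and
\[ \overline{H_2(C)}\cong\Hom_R(H_2(C),R). \]
The Noetherian domain $R$ has a skew field of fractions. The rank of $H_2(C)$ over it is $\chi(X)\operatorname{rank}_kV=0$. Hence $\Hom_R(H_2(C),R)=0$, and so $H_2(C)=0$.
\end{proof}

Over $\C$, the idea that a nonzero higher signature forces nonzero twisted homology goes back to Novikov and Lusztig \cite{Lu}. We also need it in characteristic $2$.

\begin{lemma}\label{sign}
We have $H_*(C)\neq0$ in each of the following cases:
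\begin{enumerate}
\item[(i)] $k=\C$ with complex conjugation, $V\ne0$ is positive definite, and $\deg f\ne0$;
\item[(ii)] $k=\F_{q^2}$ with $\bar\lambda=\lambda^q$, and both $\dim V$ and $\deg f$ are odd.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases there is $z\in k$ with $z+\bar z=1$. In (ii) this is the surjectivity of the trace, which also holds for even $q$. So symmetric and quadratic $L$-theory agree over $k$ and over $k[P]$. Let $\mathbf L(k)$ be the periodic $L$-theory spectrum of $k$. The group $L_0(k)$ is the Witt group of hermitian forms. It is $\Z$, detected by the signature, in case (i). It is $\Z/2$, detected by the dimension, in case (ii).

We use Ranicki's description of $H_4(B;\mathbf L(k))$ as the cobordism group of locally Poincar\'e complexes over a triangulation of $B$ \cite[\S\S9, 13, 14]{Ra}. Make $f$ transverse to the dual cells of the triangulation. The preimages of the dual cells are compact manifolds with corners. Their chain complexes with coefficients in $V$, together with their Poincar\'e--Lefschetz duality structures, define a class $x\in H_4(B;\mathbf L(k))$. By construction it has the following two properties.
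\begin{itemize}
\item The assembly map $H_4(B;\mathbf L(k))\to L_4(k[P])$ glues these complexes over the universal cover of $B$. So it sends $x$ to the class of the Poincar\'e complex $C$.
\item Let $b$ be the barycentre of a $4$-simplex. The image of $x$ in $H_4(B,B\setminus\{b\};\mathbf L(k))=L_0(k)$ is the class of the oriented $0$-manifold $f^{-1}(b)$ with coefficients in $V$. This class is $(\deg f)[V]$.
\end{itemize}
By hypothesis $(\deg f)[V]\ne0$, so $x\ne0$.

The group $P$ is poly-$\Z$, in particular torsion-free. The $L$-theoretic Farrell--Jones conjecture holds for such groups with coefficients in any ring with involution \cite{BFL}. Thus the assembly map
\[ H_4(B;\mathbf L^{\langle-\infty\rangle}(k))\to L_4^{\langle-\infty\rangle}(k[P]) \]
is an isomorphism. Also $\mathbf L(k)\to\mathbf L^{\langle-\infty\rangle}(k)$ is an equivalence, because a field has trivial $\widetilde K_0$ and trivial negative $K$-groups. Therefore the class of $C$ in $L_4(k[P])$ is nonzero.

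A finite free complex with vanishing homology is contractible, and so represents zero. Hence $H_*(C)\ne0$.
\end{proof}

\section{Proofs of the main results}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{map} there are a finite cover $X$ of $M$ and an epimorphism $\phi\colon G=\pi_1X\to P$ onto the group of a torus bundle. In this proof we put $N=\ker\phi$. Step 5 shows that this is the subgroup in the statement.

For a finite index subgroup $G'\le G$, write $N'=N\cap G'$. The epimorphism $G'\to\phi(G')$ has kernel $N'$. It is induced by a map from an SCY manifold with $\chi=0$ to a torus bundle, and this map has odd degree by Proposition \ref{map}. So Lemmas \ref{dual} and \ref{sign} give the following.
\begin{itemize}
\item[$(*)$] Let $V$ be a nonzero finite dimensional unitary representation of $G'$ over $\C$, or a one-dimensional unitary representation of $G'$ over $\F_{q^2}$. If $H_0(N';V)=0$, then $H_1(N';V)\ne0$.
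\end{itemize}

We need one more observation. Suppose that $H_1(N';\F_p)\ne0$. By (P2), this $\Z[\phi(G')]$-module has a nonzero finite quotient $S$. The group $G'/\ker(N'\to S)$ is polycyclic of Hirsch length $4$, and contains $S$ as a normal subgroup. By (P1) we obtain:
\begin{itemize}
\item[$(**)$] If $H_1(N';\F_p)\ne0$, then some finite index subgroup $G''\le G'$ containing $N'$ has an epimorphism onto $\Z/p\times Q$ that maps $N'$ onto $\Z/p$. Here $Q$ is poly-$\Z$ of Hirsch length $4$.
\end{itemize}

\smallskip\noindent
\emph{Step 1: $H_1(N';\F_2)=0$ for every $G'$.}
Otherwise, by $(**)$ and Lemma \ref{rank}, a finite index subgroup of $G$ maps onto $(\Z/2)^5$. This contradicts Proposition \ref{two}.

\smallskip\noindent
\emph{Step 2: $H_1(N';\F_p)=0$ for every $G'$ and every prime $p\equiv3\pmod8$.}
Suppose not. By $(**)$, after shrinking $G'$, there is a homomorphism $\psi\colon G'\to\Z/p$ that is nontrivial on $N'$. Since $2$ is not a square modulo $p$, the number $q=2^{(p-1)/2}$ satisfies $p\mid q+1$. Hence $k=\F_{q^2}$ contains an element $\zeta$ of order $p$, and $\zeta\bar\zeta=\zeta^{q+1}=1$.

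Let $g\in G'$ act on $V=k$ by $\zeta^{\psi(g)}$. This representation is unitary, and $H_0(N';V)=0$. The subgroup $N''=N\cap\ker\psi$ acts trivially on $V$. Step 1, applied to $\ker\psi$, gives
\[ H_1(N'';V)=H_1(N'';\F_2)\otimes k=0. \]
The index $[N':N'']=p$ is invertible in $k$, so $H_1(N';V)=0$ by transfer. This contradicts $(*)$.

\smallskip\noindent
\emph{Step 3: $H_1(N';\Q)=0$ for every $G'$.}
This follows from Step 2 and (P3), since there are infinitely many primes $p\equiv3\pmod 8$.

\smallskip\noindent
\emph{Step 4: every epimorphism from $G$ to a finite group $\Gamma$ kills $N$.}
Suppose not. Let $V$ be the orthogonal complement of the $N$-invariant vectors in the regular representation $\C\Gamma$. Since $N$ is normal, $V$ is a unitary representation of $G$. It is nonzero, and $H_0(N;V)=0$. Put $G'=\ker(G\to\Gamma)$. By Step 3, $H_1(N';V)=H_1(N';\Q)\otimes V=0$. By transfer $H_1(N;V)=0$, which contradicts $(*)$.

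\smallskip\noindent
\emph{Step 5: conclusion.}
By Step 4 and the residual finiteness of $P$, the group $N$ is the intersection of all finite index subgroups of $G$. Since $G$ has finite index in $\pi_1M$, it is also the intersection of all finite index subgroups of $\pi_1M$. In particular $N$ is normal in $\pi_1M$, and $\Pi=\pi_1M/N$ is virtually polycyclic of Hirsch length $4$.

Suppose that $H_1(N;\Z)\ne0$. By (P2) it has a nonzero finite quotient module $S$. The group $G/\ker(N\to S)$ is polycyclic, hence residually finite, and $N$ has nontrivial image in it. This contradicts Step 4. So $N$ is perfect. By Lemma \ref{dual} with $V=\Z$, the cover $\bar M$ with fundamental group $N$ has the integral homology of a point.

Thus $C_*(\bar M)$ is a free resolution of $\Z$ over $\Z\Pi$ of finite length. It follows that $\Pi$ is torsion-free and that $H_*(\Pi;\Z)=H_*(M;\Z)$. By Lemma \ref{bundle}, $\Pi=\pi_1B$ for a torus bundle $B$. The classifying map $M\to B$ induces a map of free resolutions $C_*(\bar M)\to C_*(\widetilde B)$. This is a chain homotopy equivalence over $\Z\Pi$, which gives the statement on local coefficients.
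\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
If $b_1(M)=0$, then $M$ has no nontrivial finite covers, so $vb_1(M;\F_p)=0$. Otherwise let $M\to B$ be as in Theorem \ref{A}. Every finite cover $M'$ of $M$ is pulled back from a finite cover $B'$ of $B$, and $M'\to B'$ is an integral homology equivalence. The manifold $B'$ is a torus bundle, so $\pi_1B'$ is generated by four elements. Hence $\dim H_1(M';\F_p)\le4$. By Lemma \ref{rank} the value $4$ is attained.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
If $b_1(M)=0$, then $\pi_1M$ has no nontrivial finite quotient, and so it is also perfect. Under either hypothesis it is trivial, and $M$ is homeomorphic to $K3$ by \cite{MS}.

If $b_1(M)>0$, either hypothesis forces the perfect group $N$ of Theorem \ref{A} to be trivial. Then the universal cover of $M$ is contractible, so $M\to B$ is a homotopy equivalence. Homotopy equivalent closed aspherical $4$-manifolds with polycyclic fundamental group are homeomorphic \cite[\S11.5]{FQ}.
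\end{proof}

\begin{remark}
Theorem \ref{A} excludes $\pi_1M=\Z^2$, the case left open in \cite{FV13}. In particular, no SCY manifold is homeomorphic to $S^2\times T^2$.

It also recovers the description of the orbit space in \cite{FV11}. Suppose that $M$ has a free circle action with orbit space $Y$. Then $\chi(M)=0$, so $b_1(M)\ge2$. Since $3$-manifold groups are residually finite, the perfect group $N$ lies in the cyclic kernel of $\pi_1M\to\pi_1Y$, and hence is trivial. So $\pi_1Y$ is polycyclic of Hirsch length at least $3$, and $b_1(Y)\ge1$. By Stallings' fibration theorem and the Poincar\'e conjecture, $Y$ is a $T^2$-bundle over $S^1$. Moreover $M$ is homeomorphic to a torus bundle, including in the case excepted in \cite{FV11}.
\end{remark}

\end{document}
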